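\documentclass[12pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dnu}{\frac{d\nu}{\nu}}

\title{Subcritical singular SPDEs for H\"ormander operators\\ with H\"older coefficients}
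\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct renormalised local solutions, in the full subcritical regime, to systems of singular SPDEs of the form
\[
\Big(\partial_t+X_0-\sum_{i,j=1}^q a_{i,j}(t,x)X_iX_j\Big)u=\sum_{\fl} b_\fl(t,x)\,f_\fl(u,X_1u,\dots,X_qu)\,\xi_\fl\ .
\]
The $a_{i,j}$ are H\"older continuous with an arbitrarily small exponent, the $b_\fl$ are bounded and measurable, and the Gaussian noise, which is at most as rough as white noise, need not be stationary. We cover every bracket generating family $X_1,\dots,X_q$ on a closed manifold (with $X_0=0$), whether equiregular or not, as well as kinetic Fokker--Planck operators. The proof makes no comparison with a translation invariant equation. It combines a flow equation for Feynman diagrams with a bound on the metric entropy of local solutions to the linear equation.
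\end{abstract}

\tableofcontents

\section{Introduction}

For operators with constant coefficients and stationary noise, the local theory of subcritical SPDEs is a black box \cite{Hai14,BHZ19,CH16,BCCH21}. Singh \cite{Sin23} solved the g-PAM, $\phi^4_2$, $\phi^4_3$ and KPZ equations for uniformly parabolic operators with smooth variable coefficients. He left open the treatment of sub-elliptic and ultra-parabolic operators, the regularity that the coefficients really need, and a proof of convergence for general equations. The last point was settled for sufficiently smooth coefficients in \cite{BSS25}.

We address the three points together. Consider
\begin{equation}\label{eq:main}
Lu=\sum_{\fl\in\fL} b_\fl\, f_\fl(u,\nabla u)\,\xi_\fl\,\be_\fl\ ,\qquad L=\partial_t+X_0-\sum_{i,j=1}^q a_{i,j}X_iX_j\ ,
\end{equation}
where $u$ takes values in $\R^m$, the $\be_\fl$ are coordinate vectors, $\nabla=(X_1,\dots,X_q)$, and each $\xi_\fl$ is either $1$ or a Gaussian noise. Our main result, Theorem~\ref{thm:main}, says that every subcritical equation of this form can be renormalised by counterterms with deterministic coefficient functions, provided that the noise is not rougher than white. The hypotheses on the linear part are a volume bound, an upper bound on the fundamental solution and its gradient, and an interior estimate of order less than two. In particular:
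\begin{itemize}
\item The regularity required of the coefficients does not depend on the equation. H\"older continuity of the $a_{i,j}$, with any exponent, and boundedness of the $b_\fl$ suffice however close the equation is to criticality.
\item The vector fields may be any family satisfying H\"ormander's condition on a closed manifold. Their rank and the local homogeneous dimension may jump, as they do for the Grushin operator $\partial_x^2+x^2\partial_y^2$.
\item Kinetic operators $\partial_t+v\cdot\nabla_x-\sum a_{i,j}(t,x,v)\partial_{v_i}\partial_{v_j}$ are included, for $b_\fl$ of compact support.
\end{itemize}

\subsection{Heuristics}

Freezing a $\cC^\theta$ coefficient produces a relative error $r^\theta$ at scale $r$. This compensates a divergence of order $r^{-\lambda}$ only if $\theta>\lambda$, so that more singular equations seem to require smoother coefficients. For the Grushin operator even smoothness does not help. Near $\{x=0\}$ the geometry changes at the scale $|x|$, and no single translation invariant model describes all smaller scales. Two observations allow us to avoid freezing altogether.

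First, the diagrams of an SPDE are directed. Suppose that a divergent subdiagram is Taylor expanded around its root. The expansion then never differentiates the covariance of the noise, the functions $b_\fl$, or the fundamental solution $G(z,z')$ in its second variable. By subcriticality it uses fewer than two derivatives of $G$ in the first variable, and these are available for H\"older coefficients. This yields moment bounds for each fixed choice of test functions.

Second, a pathwise argument needs these bounds uniformly over all test functions that can be built from the solution. Usually this follows from Kolmogorov's criterion and a large number of derivatives, which we do not have. However, the part of the solution living at scale $r$ is a locally finite sum of cut-off \emph{solutions of $Lh=0$}. Bounded sets of such solutions have metric entropy which is only polylogarithmic, however rough the coefficients are. This is small enough for chaining in a Wiener chaos of any order.

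\subsection{Non-translation invariant SPDEs and flow equations}

The closest general result is \cite{BSS25}. It works on $\R^d$ with stationary noise, freezes coefficients at the level of models, and assumes a number of derivatives which depends on the equation. In return its counterterms are local functions of the coefficients. Regularity structures were extended to Riemannian manifolds in \cite{HS23} and to homogeneous Lie groups in \cite{MS25}, with stochastic estimates for particular equations. Particular equations were also treated by semigroup methods in \cite{BB16}, for the constant coefficient kinetic operator in \cite{HZZZ24}, for H\"older coefficients in divergence form in \cite{CFX23}, and in the Da Prato--Debussche regime on metric measure spaces in \cite{CY26}. The linear Anderson model for the harmonic oscillator is constructed in the full subcritical regime in \cite{FMM26}.

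We use the renormalisation group approach of Kupiainen \cite{Kup16} and Duch \cite{Duc25}, which goes back to Polchinski \cite{Pol84}. The effective non-linearity, its flow equation and the equation for the remainder are due to Duch. For their versions with elementary differentials and trees see \cite{CF24,BM25}. The iteration behind our entropy bound is borrowed from the low rank approximation of Green's functions in numerical analysis \cite{BH03,BL11}. To our knowledge, its use in place of Kolmogorov's criterion and the diagram estimates of Section~\ref{sec:counter} in this generality are new.

\subsubsection*{Structure of the article}
Section~\ref{sec:heat} states the assumptions on $L$, verifies them in the examples, and proves the Taylor and entropy estimates. The counterterms are constructed in Section~\ref{sec:counter}. Section~\ref{sec:stoch} turns moment bounds into pathwise bounds. The main results are stated and proved in Section~\ref{sec:main}.

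\subsubsection*{Scope for generalisation}
Our solutions are local in time and start from smooth data. The counterterms are given by an explicit recursion of BPHZ type. Unlike those of \cite{Sin23,BSS25} they are not functions of a jet of the coefficients, and we do not single out a finite dimensional family of solutions. We also do not study the dependence of the solution on the coefficients. The proof applies to any drift $X_0$ for which the assumptions of Section~\ref{sec:heat} can be checked.

\section{Heat Kernels}\label{sec:heat}

Let $M$ be a connected manifold with a smooth positive density and let $X_0,\dots,X_q$ be smooth complete vector fields on $M$. We write $z=(t,x)$ for points of $N=\R\times M$ and $Y=\partial_t+X_0$. Let $d$ be a metric which induces the topology of $N$ and has compact closed balls, and set $V(z,r)=|B(z,r)|$. Estimates are uniform for radii and distances in any bounded range, and $C,c>0$ denote constants that may change from line to line.

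For $\sigma\in(1,2)$ put
\[
[\varphi]_{\sigma-1}=\sup_{z\ne z'}\frac{|\varphi(z)-\varphi(z')|}{d(z,z')^{\sigma-1}}\ ,\qquad
[\varphi]_\sigma=[\nabla\varphi]_{\sigma-1}+\sup_{z,\,h\neq0}\frac{|\varphi(e^{hY}z)-\varphi(z)|}{|h|^{\sigma/2}}\ .
\]
We use the pointed norms
\[
|\varphi|_{z,r}=|\varphi(z)|+r^{\sigma-1}[\varphi]_{\sigma-1}\ ,\qquad\text{resp.}\qquad
|\varphi|_{z,r}=|\varphi(z)|+r|\nabla\varphi(z)|+r^\sigma[\varphi]_\sigma\ .
\]
Their suprema over $z$ are denoted by $\|\varphi\|_{\sigma-1,r}$ and $\|\varphi\|_{\sigma,r}$, and the corresponding spaces of continuous functions by $\cC^{\sigma-1}$ and $\cC^\sigma$. The space in which $\varphi$ is taken determines which pointed norm is meant.

\begin{assumption}\label{ass:geo}
There is $Q>0$ such that the following holds.
\begin{enumerate}
\item $V(z,2r)\lesssim V(z,r)$ and $V(z,r)\gtrsim r^Q$. Moreover $|t-t'|\lesssim d(z,z')^2$, and for every interval $I$ one has $|B(z,r)\cap(I\times M)|\lesssim r^{-2}|I|\,V(z,r)$.
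\item $d(z,e^{hY}z)\lesssim|h|^{1/2}$. Points $z,z'$ at distance $r$ can be joined inside $B(z,Cr)$ by at most $C$ arcs. Each arc is an integral curve of $\pm Y$ of duration at most $Cr^2$, or has velocity $\sum_{i\geq 1} v_iX_i$ with $\int|v|\le Cr$.
\item For all $z,r$ there is a smooth $\chi$, equal to $1$ on $B(z,r)$ and supported in $B(z,Cr)$, with $\|\chi\|_{\sigma,r}\lesssim1$ for every $\sigma\in(1,2)$.
\end{enumerate}
\end{assumption}

By the second item, a function $\varphi\in\cC^\sigma$ has Lipschitz constant $\lesssim r^{-1}|\varphi|_{z,r}$ on $B(z,Cr)$. We use the following consequences without comment. One has $\cC^\sigma\subset\cC^{\sigma-1}$. Both spaces are algebras, stable under composition with smooth functions, uniformly in the scale $r$. Pointed norms at points within distance $Cr$ are equivalent. Finally, if $\psi$ is supported in $B(z,Cr)$, then $\|\psi\varphi\|_{\cdot,r}\lesssim\|\psi\|_{\cdot,r}|\varphi|_{z,r}$, the product being measured in the larger of the two spaces involved.

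Solutions of $Lh=0$ are understood classically: $h$, $X_ih$, $X_iX_jh$ and $Yh$ are continuous.

\begin{assumption}\label{ass:ker}
The operator $L$ has a Borel fundamental solution $G(z,z')$ which vanishes for $t\le t'$ and satisfies, with $r=d(z,z')$,
\begin{equation}\label{eq:G}
|G(z,z')|+r|\nabla_zG(z,z')|\lesssim r^2/V(z,r)\ .
\end{equation}
The function $G(\cdot,z')$ solves $Lh=0$ away from $z'$. For bounded $f$ of compact support, $Gf$ solves $Lh=0$ away from that support. For each $\sigma\in(1,2)$, every solution on $B(z,r)$ satisfies
\begin{equation}\label{eq:interior}
r^\sigma[h]_{\sigma;B(z,cr)}\lesssim\sup_{B(z,r)}\big(|h|+r|\nabla h|\big)\ ,
\end{equation}
where the seminorm is restricted to pairs of points in $B(z,cr)$.
\end{assumption}

\subsection{Sub-elliptic and kinetic operators}

\begin{prop}\label{prop:examples}
Let $(a_{i,j})$ be symmetric, bounded, uniformly positive definite, and uniformly H\"older continuous for $d$ with some positive exponent. Assumptions~\ref{ass:geo} and~\ref{ass:ker} hold in the following cases.
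\begin{enumerate}
\item $M$ is closed, $X_0=0$, the fields $X_1,\dots,X_q$ satisfy H\"ormander's condition, and $d=|t-t'|^{1/2}+d_M$ with $d_M$ the control distance. Here $Q-2$ is the maximum over $M$ of the pointwise homogeneous dimension.
\item $M=\R^{n}_x\times\R^n_v$, $X_0=v\cdot\nabla_x$, $X_i=\partial_{v_i}$, and $d$ is a left invariant homogeneous metric on the Galilean group. Here $Q=4n+2$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the first case. By \cite{NSW85} the volume $V_M(x,r)$ of a control ball is comparable to $\sum_I|\lambda_I(x)|r^{|I|}$. The sum is over finitely many $(\dim M)$-tuples of brackets, $\lambda_I$ is their determinant and $|I|$ their total length. Together with compactness and $V\asymp r^2V_M$ this gives the first item of Assumption~\ref{ass:geo}. The second is the definition of $d_M$. The third follows from \cite{NS01}, which provides bump functions at scale $r$ whose derivatives of order $k$ along the $X_i$ are $O(r^{-k})$.

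In a chart, the main theorem of \cite{BBLU10} gives a fundamental solution $\Gamma$, which solves the Cauchy problem for H\"older sources and satisfies, for bounded $\varrho=\sqrt{t-t'}$,
\[
|\Gamma|+\varrho|X_i\Gamma|+\varrho^2\big(|X_iX_j\Gamma|+|\partial_t\Gamma|\big)\lesssim V_M(x,\varrho)^{-1}e^{-c\,d_M(x,x')^2/\varrho^2}\ .
\]
By doubling, $\Gamma$ satisfies \eqref{eq:G} and $|X_iX_j\Gamma|+|\partial_t\Gamma|\lesssim1/V(z,d(z,z'))$. Take a partition of unity $\psi_k$ subordinate to charts, and cut-offs $\psi_k'$ equal to $1$ near the support of $\psi_k$. Then $G'=\sum_k\psi_k'\Gamma_k\psi_k$ satisfies $LG'=\delta+E$, with $E$ bounded and H\"older continuous in its first variable. The Volterra series $G=G'\sum_{j\ge0}(-E)^j$ is the required kernel.

To prove \eqref{eq:interior}, assume that its right hand side equals $1$. Let $\chi$ be a bump function supported in $B(z,r)$ and equal to $1$ on $B(z,r/C)$. By the maximum principle
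\[
\chi h=\Gamma\Big(hL\chi-2\sum_{i,j}a_{i,j}X_i\chi\,X_jh\Big)\ .
\]
The source is $O(r^{-2})$ and vanishes on $B(z,r/C)$. Hence $|X_iX_jh|+|\partial_th|\lesssim r^{-2}$ on $B(z,r/2C)$. It remains to bound the time increments of $X_ih$. These are $O(r^{-2}|t-t'|^{1/2})$, as one sees by comparing $X_ih$ with the difference quotient of $h$ along $X_i$ with step $|t-t'|^{1/2}$.

In the second case, translations and dilations reduce Assumption~\ref{ass:geo} to $z=0$ and $r=1$, where it is elementary. The $x$-directions are reached by commutators of the flows of $Y$ and $X_i$. The fundamental solution is constructed in \cite{DP05}. There $|G|$, $\varrho|X_iG|$ and $\varrho^2(|X_iX_jG|+|YG|)$ are bounded by a multiple of a constant coefficient Kolmogorov kernel, which is homogeneous of degree $2-Q$. This gives \eqref{eq:G}. The Schauder estimate of \cite{IM21} bounds a kinetic H\"older norm of order greater than two of a solution by its supremum on a larger cylinder. Rescaling it gives \eqref{eq:interior}.
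\end{proof}

\subsection{Taylor expansions of first order}

Where the $X_i$ become linearly dependent there are no coordinates dual to them. The following substitute depends on the scale. From now on $\sigma\in(1,2)$ is fixed; its value is chosen in Section~\ref{sec:trees}.

\begin{lemma}\label{lem:taylor}
There are $P_{z,r}\in(\cC^\sigma)^q$ such that, for $r\le\mu\le1$ and $\varphi\in\cC^\sigma$,
\[
|P_{z,r}|_{z,r}\lesssim r\ ,\qquad \big|\varphi-\varphi(z)-\nabla\varphi(z)\cdot P_{z,r}\big|_{z,r}\lesssim(r/\mu)^\sigma|\varphi|_{z,\mu}\ .
\]
For $z$ in each set of a countable Borel partition of $N$, $P_{z,r}$ is a linear combination of finitely many fixed functions. The coefficients are Borel in $(z,r)$ and bounded for fixed $r$.
\end{lemma}

\begin{proof}
Choose a countable subset $\mathcal D$ of the unit ball of $\|\cdot\|_{\sigma,1}$ whose gradients are dense, for locally uniform convergence, among the gradients of that ball. Let $k$ be the dimension of $\{\nabla\varphi(z):\varphi\in\cC^\sigma\}\subset\R^q$. In an enumeration of $\mathcal D^k$, let $(\varphi_1,\dots,\varphi_k)$ be the first tuple for which the $k$-volume spanned by the $\nabla\varphi_j(z)$ exceeds half of its supremum. This choice is Borel in $z$. Let $B$ be the matrix with columns $\nabla\varphi_j(z)$. Cutting $\varphi$ off at scale one and using Cramer's rule, we find $\nabla\varphi(z)=B\zeta$ with $|\zeta|\lesssim|\varphi|_{z,1}$.

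Set $h=r^{\sigma-1}$ and $B^\dagger=(B^TB+h^2)^{-1}B^T$, and define for $v\in\R^q$
\[
v\cdot P_{z,r}=\sum_j(B^\dagger v)_j\big(\varphi_j-\varphi_j(z)\big)\ .
\]
The singular value decomposition gives $|B^\dagger|\le h^{-1}$, $|BB^\dagger|\le1$, $|B^\dagger B|\le1$ and $|B-BB^\dagger B|\le h$. The first two inequalities give $|P_{z,r}|_{z,r}\lesssim r+r^\sigma/h=2r$. By the last two, the Taylor remainder has gradient at most $h|\zeta|$ at $z$ and seminorm at most $[\varphi]_\sigma+C|\zeta|$. It vanishes at $z$. Its pointed norm is thus $\lesssim r^\sigma|\varphi|_{z,1}\le(r/\mu)^\sigma|\varphi|_{z,\mu}$.
\end{proof}

\subsection{Decomposition into scales and metric entropy}\label{sec:decomp}

For $l\ge1$, use a maximal $2^{-l}$-separated set to partition $N$ into Borel \emph{cells} $\Delta$ of level $l$, with $B(z_\Delta,2^{-l-1})\subset\Delta\subset B(z_\Delta,2^{-l})$. Let $\chi_\Delta$ be a bump function equal to $1$ on $B(z_\Delta,2^{1-l})$ and put $\chi_l(z,z')=\sum_\Delta\chi_\Delta(z)\one_\Delta(z')$. Let $\chi_0(z,z')$ be any smooth function which equals $1$ near the diagonal and vanishes beyond a fixed distance from it. For $l\geq 0$ define
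\[
G_{\le2^{-l}}=\chi_lG\ ,\qquad G_l=(\chi_l-\chi_{l+1})G\ .
\]
We extend $G_{\le\mu}$ to $\mu\in(0,1]$ so that it is affine in $\log\mu$ between dyadic values. A dot denotes $\mu\partial_\mu$, so that $\dot G_\mu:=\dot G_{\le\mu}=G_l/\log2$ for $2^{-l-1}<\mu<2^{-l}$.

Fix a compact set $S\subset N$. The second variable of all kernels is restricted to $S$. By \eqref{eq:G} and \eqref{eq:interior}, $\dot G_\mu(\cdot,z')$ is supported in $B(z',C\mu)$ and
\begin{equation}\label{eq:Gdot}
\|\dot G_\mu(\cdot,z')\|_{\sigma,\mu}\lesssim\frac{\mu^2}{V(z',\mu)}\ ,\qquad\text{hence}\qquad \int\big(|G_{\le\mu}|+\mu|\nabla G_{\le\mu}|\big)(z,z')\,dz'\lesssim\mu^2\ .
\end{equation}
The same holds for a larger $\sigma$. For fixed $\mu$ the functions $\dot G_\mu(\cdot,z')$ therefore form a relatively compact subset of $\cC^\sigma$.

Let $\chi_*\in C_c^\infty(N)$ equal $1$ on the support of $\chi_\Delta$ for every cell which meets $S$. Put $\tilde G_0=(\chi_*(z)-\chi_1)G$ and $\tilde G_l=G_l$ for $l\ge1$. Then $\chi_*G=\sum_l\tilde G_l$, and for $f$ supported in $S$
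\begin{equation}\label{eq:pieces}
\tilde G_lf=\sum_{\Lambda\text{ of level }l}\chi_\Lambda\,G(\one_\Lambda f)\ .
\end{equation}
Here a \emph{piece} of level $l\ge1$ is an intersection $\Lambda=\Delta\cap\Delta'$ of cells of levels $l$ and $l+1$, and $\chi_\Lambda=\chi_\Delta-\chi_{\Delta'}$. A piece of level $0$ is a cell $\Delta'$ of level $1$, and $\chi_\Lambda=\chi_*-\chi_{\Delta'}$. We keep only the pieces which meet $S$.

The function $\chi_\Lambda$ vanishes within distance $2^{-l-1}$ of $\Lambda$. Let $O_\Lambda$ be the $2^{-l-2}$-neighbourhood of its support. Let $\cH_\Lambda$ be the set of solutions of $Lh=0$ on $O_\Lambda$ with $|h|\le1$ and $|X_ih|\le2^l$ for all $i\geq 1$.

\begin{lemma}\label{lem:entropy}
One has $\|\chi_\Lambda h\|_{\sigma,2^{-l}}\lesssim1$ for $h\in\cH_\Lambda$. For $\eta\in(0,1]$, the set $\cH_\Lambda$ can be covered by $\exp\big(C(1+|\log\eta|)^C\big)$ sets of diameter at most $\eta$ for the pseudometric $\|\chi_\Lambda(h-h')\|_{\sigma,2^{-l}}$. The constants do not depend on $\Lambda$.
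\end{lemma}

\begin{proof}
Write $r=2^{-l}$ and $\|h\|_O=\sup_O(|h|\vee r\max_i|X_ih|)$. Given $J\ge1$ and $0\le j\le J$, let $O_j$ be the neighbourhood of the support of $\chi_\Lambda$ of radius $r(2-j/J)/8$. Thus $O_0=O_\Lambda$. By \eqref{eq:interior}, solutions satisfy $\|\chi_\Lambda h\|_{\sigma,r}\lesssim\|h\|_{O_J}$. In particular the first claim holds.

Let $h$ be a solution with $\|h\|_{O_j}\le1$. Apply \eqref{eq:interior} on balls of radius $r/8J$ centred in $O_{j+1}$. It shows that $h$ and $rX_ih$ oscillate by at most $1/8$ on balls of radius $crJ^{-C}$ centred in $O_{j+1}$. By doubling, $CJ^{C}$ such balls cover $O_{j+1}$. Record the values of $h$ and $rX_ih$ at their centres with precision $1/4$. This splits the unit ball of solutions on $O_j$ into $\exp(CJ^C)$ classes of diameter at most $1/2$ for $\|\cdot\|_{O_{j+1}}$.

Since $L$ is linear, each class lies in a translate of one half of the unit ball of solutions on $O_{j+1}$. We can therefore iterate. After $J$ steps we obtain $\exp(CJ^{C+1})$ classes of diameter at most $2^{1-J}$ for $\|\cdot\|_{O_J}$. Take $J=C+\lceil|\log_2\eta|\rceil$.
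\end{proof}

\section{Counterterms}\label{sec:counter}

\subsection{Noise, non-linearity and trees}\label{sec:trees}

Let $\fL=\fL_0\sqcup\fL_1$ be finite, with $\xi_\fl=1$ for $\fl\in\fL_0$. The $f_\fl$ are smooth and scalar. The $b_\fl$ are bounded Borel functions which vanish for $x$ outside a compact set. We solve the equation for $t\in[0,1]$, and the counterterms will depend only on the data within a bounded distance. We may thus truncate the $b_\fl$ at large $|t|$ and assume that they are supported in $S$.

\begin{assumption}\label{ass:noise}
Let $s\in[0,Q/2)$ and $\beta=s-Q/2$. The fields $\xi_{\fl,\eps}$, with $\fl\in\fL_1$ and $\eps\in(0,1]$, are continuous, centred and jointly Gaussian. Let $\sC(z,z')=\E[\xi_{\fl,\eps}(z)\xi_{\fl',\eps'}(z')]$ and $r=d(z,z')+\eps\vee\eps'$.
\begin{enumerate}
\item $|\sC(z,z')|\lesssim r^{2s}/V(z,r)$. If $s=0$, then in addition $\sC(z,z')=0$ for $r>C(\eps\vee\eps')$.
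\item As $\eps,\eps'\to0$, $\sC$ converges locally uniformly off the diagonal. Moreover $\int\varphi\,\xi_{\fl,\eps}$ converges in $L^2$ for each bounded Borel $\varphi$ of compact support.
\end{enumerate}
\end{assumption}

\begin{remark}
Let $\xi$ be white noise on $N$, and let $\rho_\eps(z,z')$ be $(1-d(z,z')/\eps)_+$ normalised to have integral one in $z$. Then $\xi_\eps=\rho_\eps\xi$ satisfies the assumption with $s=0$. If $V(z,r)\asymp r^Q$, the bound on $\sC$ is the usual $|\sC|\lesssim r^{2\beta}$. Noise which is constant in time is treated in Section~\ref{sec:spatial}.
\end{remark}

The components of $u$ are variables of order $0$ and those of $\nabla u$ are variables of order $1$. A variable of order $k$ is \emph{regular} if $k<\beta+2$, and \emph{singular} otherwise.

\begin{assumption}[Subcriticality]\label{ass:sub}
For $\fl\in\fL_1$, $f_\fl$ depends only on regular variables. For $\fl\in\fL_0$, $f_\fl$ is a polynomial in the singular variables whose coefficients are smooth functions of the regular ones. Each of its monomials, with singular factors of orders $k_1,\dots,k_j$, satisfies $\sum_i(\beta+2-k_i)>\beta$.
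\end{assumption}

Put $\alpha=\beta+2-\delta$. Choose $\delta\in(0,1)$ so small that $[\alpha,\beta+2)$ contains no integer and every monomial satisfies $\sum_i(\alpha-k_i)\ge\beta$. Then fix $\sigma\in(2-\delta,2)$ and an integer $n_0$ with $\beta+\delta n_0\ge\delta$.

A \emph{tree} $\tau$ is a planar rooted tree, with root $o$ and $n(\tau)$ edges. Each vertex $v$ has a type $\fl(v)\in\fL$ and is called a noise vertex if $\fl(v)\in\fL_1$. Each edge has a label $\nabla_e\in\{\mathrm{id},X_1,\dots,X_q\}$, of order $k_e\in\{0,1\}$. Let $\Upsilon_v$ be obtained by differentiating $f_{\fl(v)}$ once for each edge $e$ from $v$ to a child $w$, with respect to the variable $\nabla_eu\cdot\be_{\fl(w)}$. We write $\Upsilon_v[u]=\Upsilon_v(u,\nabla u)$.

Let $\cT$ be the finite set of trees with $n(\tau)\le n_0$ for which no $\Upsilon_v$ vanishes identically. It is closed under taking connected subtrees. Set
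\[
|\tau|=\beta\,\#\{\text{noise vertices}\}+\sum_e(2-k_e)\ ,\qquad \theta_v=\beta\one_{\fl(v)\in\fL_0}+\sum_{e\text{ from }v\text{ to a child}}(k_e-\alpha)_+\ .
\]
To each vertex we attach a space $\cC_v$ of test functions. It consists of the constants if $\Upsilon_v$ is constant, equals $\cC^{\sigma-1}$ if $\Upsilon_v$ depends on $\nabla u$, and equals $\cC^\sigma$ otherwise.

\begin{lemma}\label{lem:count}
Let $\tau\in\cT$.
\begin{enumerate}
\item Suppose that
\begin{equation}\label{eq:size}
\|\phi\|_{\sigma,\mu}\lesssim\mu^{-(-\alpha)_+}\ ,\qquad\|\nabla\phi\|_{\sigma-1,\mu}\lesssim\mu^{-(1-\alpha)_+}\ .
\end{equation}
Then $\Upsilon_v[\phi]$ has norm $\lesssim\mu^{\theta_v}$ in $\cC_v$ at scale $\mu$. So do its derivatives with respect to $\phi$ in directions satisfying \eqref{eq:size}.
\item One has $\theta_v\le0$ and $|\tau|+\sum_v\theta_v\ge\beta+\delta n(\tau)$.
\item If some $\Upsilon_v$ depends on a variable of order $k$, then $|\tau|\ge k-2+\delta>k-\sigma$.
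\end{enumerate}
\end{lemma}

\begin{proof}
Give a singular variable of order $k$ the degree $\alpha-k<0$, and a regular variable the degree $0$. Differentiation with respect to a variable of order $k$ raises the degree by $(k-\alpha)_+$. Every monomial of $\Upsilon_v$ thus has degree in $[\theta_v,0]$. This gives the first claim and $\theta_v\le0$. Next, since $2-k+(k-\alpha)_+\ge2-\alpha$,
\[
|\tau|+\sum_v\theta_v\ge\beta(n(\tau)+1)+(2-\alpha)n(\tau)=\beta+\delta n(\tau)\ .
\]
In the situation of the last claim a further derivative of $\Upsilon_v$ is non-zero, so that $\theta_v+(k-\alpha)_+\le0$. Hence $|\tau|\ge\beta+k-\alpha=k-2+\delta$.
\end{proof}

\subsection{Diagrams}

A \emph{diagram} $\Gamma$ consists of trees $\tau_1,\dots,\tau_j\in\cT$, with at most $2n_0+2$ vertices in total, and of a set of disjoint \emph{pairs} of noise vertices. Its edges are the tree edges and the pairs, and connectedness refers to both. Each tree carries one of two regularisation parameters $\eps,\eps'$. The roots and the unpaired noise vertices are called \emph{free}, and $U$ is the set of free vertices. For connected $\Gamma$ put
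\[
\deg\Gamma=\sum_{i=1}^j|\tau_i|-\beta\,\#\{\text{unpaired noise vertices}\}+(j-1)Q\ .
\]
A \emph{block} of $\Gamma$ is a connected subtree $\gamma$ with $n(\gamma)\geq1$ and $|\gamma|\le0$ whose noise vertices are all paired with each other, together with these pairs. Its degree is $|\gamma|$.

By Lemma~\ref{lem:count}, $|\tau_i|\ge\beta\ge-Q/2$, and $|\tau_i|=\beta$ only for a single noise vertex. It follows that a connected diagram has positive degree, with three exceptions:
\begin{itemize}
\item single vertices, which have degree $0$;
\item blocks;
\item if $s=0$, two single noise vertices joined by a pair, which have degree $0$.
\end{itemize}

A \emph{counterterm} for a block $\gamma$ acts on functions of the variables $(z_v)_{v\in\gamma}$ by
\begin{equation}\label{eq:cform}
(c^\gamma\Phi)(z)=c^\gamma_0(z)\,\Phi(z,\dots,z)+\sum_{v\ne o}c^\gamma_v(z)\cdot(\nabla_{z_v}\Phi)(z,\dots,z)\ .
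\end{equation}
The coefficients depend on the regularisation parameter and are bounded Borel functions supported in $S$. We require $c^\gamma_v=0$ unless $|\gamma|\le-1$ and $\Upsilon_v$, computed in $\gamma$, is non-constant. The root variable is never differentiated. We set $c^\Gamma=0$ if $\Gamma$ is not a block.

Let $H:\R_+\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $r$ as in Assumption~\ref{ass:noise}, put $\sC_{\le1}=\sC$ and $\sC_{\le2^{-l}}=H(2^lr)\sC$ for $l\ge1$. Interpolate affinely in $\log\mu$ and let $\sC_{>\mu}=\sC-\sC_{\le\mu}$. On $S\times S$ the kernel $\dot\sC_{\mu}=\mu\partial_\mu\sC_{\leq\mu}$ is supported within distance $C\mu$ of the diagonal, and
\begin{equation}\label{eq:Cdot}
|\dot\sC_\mu(z,z')|\lesssim\mu^{2s}/V(z,\mu)\ ,\qquad|\sC_{>\mu}|\lesssim\mu^{2\beta}\ .
\end{equation}
For fixed $\mu$ both kernels converge uniformly to continuous functions as $\eps,\eps'\to0$.

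For a tree edge $e$ from $v$ to its child $w$ let $K^e_\mu=\nabla_eG_{\le\mu}(z_v,z_w)$. For a pair $e=\{v,w\}$ let $K^e_\mu=\sC_{\le\mu}(z_v,z_w)$. Given $\varphi_v\in\cC_v$ for $v\notin U$, the \emph{amplitude} of $\Gamma$ is
\begin{equation}\label{eq:A}
A^\Gamma_\mu(z_U;\varphi)=\sum_{\cF}\int\Big(\bigotimes_{\gamma\in\cF}c^\gamma\Big)\Big[\prod_{v\notin U}\varphi_v(z_v)\prod_{v\notin\cF}b_{\fl(v)}(z_v)\prod_{e\notin\cF}K^e_\mu\Big]\ .
\end{equation}
The sum runs over all families $\cF$, possibly empty, of vertex-disjoint blocks. The notation $v\notin\cF$ or $e\notin\cF$ means that $v$ or $e$ lies in none of them. Each $c^\gamma$ collapses the variables of $\gamma$ to that of its root. The remaining variables which are not free are then integrated.

If $|\gamma|\le-1$, no $\Upsilon_v$ of $\gamma$ depends on $\nabla u$, by Lemma~\ref{lem:count}. Every edge from $\gamma$ to a child outside $\gamma$ then has order $0$. Consequently each $G_{\le\mu}$ in \eqref{eq:A} is differentiated at most once, and only in its first variable. Test functions in $\cC^{\sigma-1}$ are not differentiated. For fixed $\eps,\eps'$ the covariances are bounded, so the integrals converge absolutely by \eqref{eq:Gdot}, for almost every $z_U$.

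For small $\mu$ we also have $\sC_{\le\mu}=0$, and every tree edge outside $\cF$ contributes a factor $O(\mu)$. Thus, if $\Gamma$ is connected and has an edge, $o$ is one of its roots, and $\mu$ is small,
\begin{equation}\label{eq:crude}
\int\big(|A^\Gamma_\mu-c^\Gamma|+|\dot A^\Gamma_\mu|\big)(z_U;\varphi)\,dz_{U\setminus\{o\}}\lesssim_{\eps,\eps'}\mu\prod_{v\notin U}\sup_{B(z_o,C\mu)}\big(|\varphi_v|+|\nabla\varphi_v|\big)\ ,
\end{equation}
where the gradient is omitted if $\cC_v=\cC^{\sigma-1}$.

The blocks of $\Gamma\setminus e$ are exactly the blocks of $\Gamma$ which do not contain $e$. Differentiating \eqref{eq:A} therefore gives the flow equation
\begin{equation}\label{eq:flow}
\dot A^\Gamma_\mu=\sum_e\dot K^e_\mu\cdot A^{\Gamma\setminus e}_\mu\ .
\end{equation}
The product has the following meaning. If $e$ is a pair, both its ends are free in $\Gamma\setminus e$ and we multiply pointwise. If $e$ goes from $v$ to its child $w$, then $w$ is free in $\Gamma\setminus e$. We multiply pointwise if $v$ is free, and otherwise replace $\varphi_v$ by $\varphi_v\nabla_e\dot G_\mu(\cdot,z_w)$. This function belongs to the space $\cC_v$ of $\Gamma\setminus e$, because there $\Upsilon_v$ depends on a variable of order $k_e$. Finally, vertices which are free in $\Gamma\setminus e$ but not in $\Gamma$ are integrated against their test functions. Amplitudes factorise over connected components.

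\subsection{Choice of counterterms and uniform bounds}

Let $\Gamma$ be connected, let $o$ be one of its roots, and let $o(v)$ be the root of the tree containing $v$. We write $\|A\|_{z,\mu}\lesssim W(z)$ if there is a Borel function $\mathsf m$ with
\[
|A(z_U;\varphi)|\le \mathsf m(z_U)\prod_{v\notin U}|\varphi_v|_{z_{o(v)},\mu}\ ,\qquad\int \mathsf m(z_U)\,dz_{U\setminus\{o\}}\lesssim W(z_o)\ .
\]
This bound is pointwise in the root. It improves as $\mu$ increases.

We say that $A$ \emph{converges weakly} if $\int A(z_U;\varphi)\prod_{v\in U}\varphi_v(z_v)\,dz_U$ converges as $\eps,\eps'\to0$, whenever $\varphi_v$ is bounded and Borel for $v\in U$ and belongs to $\cC_v$ otherwise. We also require that the limit does not depend on which trees carry $\eps$ and which carry $\eps'$.

\begin{prop}\label{prop:bphz}
There are counterterms such that, for every connected $\Gamma$, every root $o$ of $\Gamma$ and every $\kappa>0$,
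\[
\|A^\Gamma_\mu\|_{z,\mu}\lesssim\mu^{\deg\Gamma-\kappa}
\]
uniformly in $z$ and $\mu,\eps,\eps'\in(0,1]$. For each $\mu$, $A^\Gamma_\mu$ converges weakly.
\end{prop}

\begin{proof}
We argue by induction on the number of edges. A single vertex has amplitude $b_\fl$. For two paired noise vertices and $s=0$, the claims follow from Assumption~\ref{ass:noise}, since $\int|\sC(z,z')|\,dz'\lesssim1$ and $\sC_{\le\mu}=\sC$ for small $\eps,\eps'$. Let now $\Gamma$ be a block or a diagram of positive degree.

\emph{Step 1: the derivative.} We claim that
\begin{equation}\label{eq:Adot}
\|\dot A^\Gamma_\nu\|_{z,\nu}\lesssim\nu^{\deg\Gamma-\kappa}\ .
\end{equation}
All vertices lie within distance $C\nu$ of $z$. Put $g_e=2-k_e$ for a tree edge and $g_e=2s$ for a pair. By \eqref{eq:Gdot} and \eqref{eq:Cdot}, multiplication by $\dot K^e_\nu$ in \eqref{eq:flow} costs a factor $\nu^{g_e}/V(z,\nu)$.

If $\Gamma\setminus e$ is connected, its degree is $\deg\Gamma-g_e+Q$, and we use $V(z,\nu)\gtrsim\nu^Q$. Otherwise it has two components, whose degrees add up to $\deg\Gamma-g_e$. We apply the induction hypothesis to the component containing $o$ with the root $o$, and to the other one with any of its roots. That root is then integrated over $B(z,C\nu)$, which cancels the factor $1/V(z,\nu)$. This proves \eqref{eq:Adot}.

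\emph{Step 2: positive degree.} By \eqref{eq:crude}, $A^\Gamma_\mu=\int_0^\mu\dot A^\Gamma_\nu\dnu$. The bound follows from \eqref{eq:Adot} with $\kappa<\deg\Gamma$.

\emph{Step 3: blocks.} Let $\Gamma=\gamma$ be a block, so that $U=\{o\}$. Write $\one$ for the tuple of test functions which are all equal to $1$. Write $P^{(v)}_{z,\nu}$ for the tuple with $P_{z,\nu}$ at $v$ and $1$ elsewhere. Define
\[
\ell_\nu(z;\varphi)=\dot A^\gamma_\nu(z;\one)\prod_{v\neq o}\varphi_v(z)+\one_{|\gamma|\le-1}\sum_v\dot A^\gamma_\nu\big(z;P^{(v)}_{z,\nu}\big)\cdot\nabla\varphi_v(z)\prod_{w\ne v,o}\varphi_w(z)\ ,
\]
where the sum is over $v\ne o$ with $\Upsilon_v$ non-constant. By \eqref{eq:flow}, $\ell_\nu$ involves only counterterms of smaller blocks. Set
\begin{equation}\label{eq:c}
c^\gamma=-\int_0^1\ell_\nu\dnu\ .
\end{equation}
For fixed $\eps$ the coefficients of $\ell_\nu$ are $O(\nu)$, by \eqref{eq:crude} and Lemma~\ref{lem:taylor}. So \eqref{eq:c} defines a counterterm, and
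\begin{equation}\label{eq:split}
A^\gamma_\mu=\int_0^\mu(\dot A^\gamma_\nu-\ell_\nu)\dnu-\int_\mu^1\ell_\nu\dnu\ .
\end{equation}

Assume that $|\varphi_v|_{z,\mu}\le1$ for all $v$. For $\nu\ge\mu$, \eqref{eq:Adot} gives
\[
|\ell_\nu(z;\varphi)|\lesssim\nu^{|\gamma|-\kappa}\big(1+\one_{|\gamma|\le-1}\,\nu/\mu\big)\ .
\]
The second integral in \eqref{eq:split} is therefore $O(\mu^{|\gamma|-\kappa})$.

For $\nu\le\mu$ write $\varphi_v=\varphi_v(z)+\varphi'_v$ and expand $\dot A^\gamma_\nu$ by multilinearity. The norm $|\varphi'_v|_{z,\nu}$ is at most $(\nu/\mu)^{\sigma-1}$ if $\cC_v=\cC^{\sigma-1}$, at most $\nu/\mu$ if $\cC_v=\cC^\sigma$, and zero otherwise. If $|\gamma|>-1$, every term of $\dot A^\gamma_\nu-\ell_\nu$ contains some $\varphi'_v$. If $|\gamma|\le-1$, no $\cC_v$ equals $\cC^{\sigma-1}$. Every term then contains two of the $\varphi_v'$ or the remainder of Lemma~\ref{lem:taylor}, and so gains $(\nu/\mu)^\sigma$.

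Each non-zero term is thus $O(\nu^{|\gamma|-\kappa}(\nu/\mu)^\varrho)$ with $\varrho\in\{\sigma-1,1,\sigma\}$. We always have $|\gamma|+\varrho>0$. For $\varrho=1$ this is the case distinction. For $\varrho=\sigma-1$ and $\varrho=\sigma$ it is the last item of Lemma~\ref{lem:count}. For small $\kappa$, the first integral in \eqref{eq:split} is therefore also $O(\mu^{|\gamma|-\kappa})$.

\emph{Step 4: convergence.} Fix $\nu$. The map $z'\mapsto\dot G_\nu(\cdot,z')$ has relatively compact range in $\cC^\sigma$, so it is a uniform limit of Borel maps with finitely many values. The kernel $\dot\sC_\nu$ converges uniformly to a continuous function, which is a uniform limit of finite sums of products. By the estimate of Step~1, the errors made in \eqref{eq:flow} by these approximations are small uniformly in small $\eps,\eps'$. The induction hypothesis now shows that $\dot A^\Gamma_\nu$ converges weakly.

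The same holds for $\ell_\nu$. Indeed, it holds when the root is restricted to one set of the partition in Lemma~\ref{lem:taylor}, and we can sum over these sets because \eqref{eq:Adot} is uniform in $z\in S$. Dominated convergence in the integrals of Steps~2 and~3 concludes the proof.
\end{proof}

\begin{remark}\label{rem:bphz}
Suppose that $X_1,\dots,X_q$ are everywhere linearly independent. In place of $P_{z,r}$ one may then use a smooth family $P_z$ with $P_z(z)=0$ and $\nabla P_z(z)=\mathrm{id}$. Formula \eqref{eq:c} becomes
\[
A^\gamma_1(z;\one)=0\ ,\qquad\text{and}\qquad A^\gamma_1\big(z;P^{(v)}_z\big)=0\quad\text{if }|\gamma|\le-1\ .
\]
This is the BPHZ centring condition, imposed at every point. It involves the kernel $\chi_0G$ and the full covariance, but not the cells. The counterterms then inherit every translation symmetry of the data, provided that $\chi_0$ and $P$ respect it.
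\end{remark}

\subsection{The initial time}

Let $A^{\Gamma,+}_\mu$ be defined by \eqref{eq:A} with $b_\fl$ replaced by $\one_{t>0}b_\fl$ and with counterterms $c^{\gamma,+}$. If $|\gamma|>-2$ we take $c^{\gamma,+}=\one_{t>0}c^\gamma$. If $|\gamma|\le-2$, all $\Upsilon_v$ are constant by Lemma~\ref{lem:count}, and we choose $c_0^{\gamma,+}$ so that $A^{\gamma,+}_1=0$. Both \eqref{eq:crude} and \eqref{eq:flow} hold for $A^{\Gamma,+}$.

Fix $p\in(0,2)$ with $|\gamma|+p>0$ for all blocks with $|\gamma|>-2$, and put $\omega_\mu(t)=(\mu/\sqrt t)^p$. By the first item of Assumption~\ref{ass:geo},
\begin{equation}\label{eq:omega}
\int_{B(z,C\mu)\cap\{t'>0\}}\big(1+\omega_\mu(t')\big)\,dz'\lesssim V(z,\mu)\ .
\end{equation}

\begin{prop}\label{prop:plus}
For connected $\Gamma$ and $z=(t,x)$ with $t>0$,
\[
\|A^{\Gamma,+}_\mu-A^\Gamma_\mu\|_{z,\mu}\lesssim\mu^{\deg\Gamma-\kappa}\omega_\mu(t)\ ,
\]
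with the same uniformity as before. Moreover $A^{\Gamma,+}_\mu$ converges weakly.
\end{prop}

\begin{proof}
We use the same induction. For a single vertex the difference vanishes. For larger diagrams we claim that
\[
\|\dot A^{\Gamma,+}_\nu-\dot A^\Gamma_\nu\|_{z,\nu}\lesssim\nu^{\deg\Gamma-\kappa}\omega_\nu(t)\ .
\]
If $t\le C\nu^2$, then $\omega_\nu(t)\gtrsim1$ and we bound the two terms separately as in Step~1. The root of a second component is integrated by \eqref{eq:omega}. If $t>C\nu^2$ with $C$ large, all vertices have times at least $t/2$. We then telescope the product over the components of $\Gamma\setminus e$ and argue as in Step~1.

If $\deg\Gamma>-2$, the two amplitudes have the same limit as $\mu\to0$, and we integrate the claim over $(0,\mu)$ using $\deg\Gamma+p>0$. Otherwise $\Gamma$ is a block with constant test functions and both amplitudes vanish at $\mu=1$. We then integrate over $(\mu,1)$ using $\deg\Gamma+p<0$. Since $\omega_\mu$ is integrable on $S\cap\{t>0\}$, weak convergence follows as in Step~4.
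\end{proof}

\subsection{Noise which is constant in time}\label{sec:spatial}

Consider the first case of Proposition~\ref{prop:examples} and noise which does not depend on $t$. We suppose that it satisfies Assumption~\ref{ass:noise} with $(M,d_M,V_M,Q-2)$ in place of $(N,d,V,Q)$, so that $\beta=s-(Q-2)/2$. Different trees of a connected diagram are now close in space but not in time. Propositions~\ref{prop:bphz} and~\ref{prop:plus} remain true after three changes.
\begin{itemize}
\item In $\deg\Gamma$ we replace $Q$ by $Q-2$.
\item In $\|\cdot\|_{z,\mu}$ the times $t_1,\dots,t_j$ of all roots are held fixed. For roots other than $o$ we integrate only over the spatial position.
\item In Proposition~\ref{prop:plus} we take all $t_i>0$ and replace $\omega_\mu$ by $\Omega_\mu=\prod_i(1+\omega_\mu(t_i))-1$.
\end{itemize}
Indeed, a pair costs $\nu^{g_e}/V_M(x,\nu)$ in Step~1. Removing a tree edge creates one new root, whose time is integrated over an interval of length $C\nu^2$ around some $t_i$. A tree edge thus costs $\nu^2\nu^{g_e}/V\asymp\nu^{g_e}/V_M$ as well. Step~1 therefore holds with $V_M$ and $Q-2$, and the other steps are unchanged.

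In Proposition~\ref{prop:plus}, the average of $\one_{t'\le0}+\one_{t'>0}\omega_\nu(t')$ over that interval is $O(1\wedge\omega_\nu(t_i))$. Telescoping gives the claim with $\Omega_\nu$. One concludes from $\Omega_\nu\le(\nu/\mu)^p\Omega_\mu$ for $\nu\le\mu$, and from $\Omega_\nu=\omega_\nu$ for blocks.

\section{Stochastic Estimates}\label{sec:stoch}

\subsection{The effective non-linearity}

For $\tau\in\cT$ with $n(\tau)\ge1$ and $|\tau|\le0$, let $c^\tau_\eps$ be the sum of $c^{\gamma,+}$ over all blocks $\gamma$ obtained by pairing all noise vertices of $\tau$. Its coefficients in \eqref{eq:cform} are denoted by $c^\tau_{\eps,0}$ and $c^\tau_{\eps,v}$. For any $\tau\in\cT$ define the random function
\[
\xi^\tau_{\eps,\mu}(z_o;\varphi)=\sum_\cF\int\Big(\bigotimes_{\tau'\in\cF}c^{\tau'}_\eps\Big)\Big[\prod_v\varphi_v(z_v)\prod_{v\notin\cF}(\one_{t>0}b_{\fl(v)}\xi_{\fl(v),\eps})(z_v)\prod_{e\notin\cF}K^e_\mu\Big]\ .
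\]
Here $\cF$ runs over families of disjoint subtrees with at least one edge and non-positive degree $|\tau'|$. All remaining variables except $z_o$ are integrated.

Let $\tau!$ be the product over all vertices of the factorial of the number of children. Suppressing $\eps$, set
\[
F^\tau_\mu[\phi]=\frac1{\tau!}\,\xi^\tau_{\eps,\mu}\big(\,\cdot\,;(\Upsilon_v[\phi])_v\big)\,\be_{\fl(o)}\ ,\qquad F_\mu=\sum_{\tau\in\cT}F^\tau_\mu\ .
\]
We define $F_0$ by the same formula with $G_{\le0}=0$.

Differentiation in $\mu$ cuts one edge of $\tau$, as in \eqref{eq:flow}. Conversely, the derivative $DF^{\tau'}_\mu$ in the direction $\dot G_\mu F^{\tau''}_\mu$ grafts $\tau''$ onto a vertex of $\tau'$. At a vertex with $j$ children there are $j+1$ planar ways to do so. They give the same value, and each has $\tau!=(j+1)\,\tau'!\,\tau''!$. Hence
\begin{equation}\label{eq:Fflow}
\dot F_\mu=DF_\mu(\dot G_\mu F_\mu)-H_\mu\ ,\qquad H_\mu=\sum_{n(\tau')+n(\tau'')\ge n_0}DF^{\tau'}_\mu\big(\dot G_\mu F^{\tau''}_\mu\big)\ ,
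\end{equation}
where $\tau',\tau''\in\cT$ and all functionals are evaluated at the same $\phi$. We write $\one_T$ for the indicator function of $\{t\le T\}$.

\begin{lemma}\label{lem:moment}
Let $\Delta$ be a cell of level $n$ and $2^{-n-1}\le\mu\le2^{-n}$. Let $\varphi_o$ be bounded and Borel, and let $\varphi_v\in\cC_v$ for $v\ne o$. Then $Z_{\eps,T}=|\Delta|^{-1}\int_\Delta\one_T\,\xi^\tau_{\eps,\mu}(z;\varphi)\,dz$ satisfies
\[
\|Z_{\eps,T}\|_{L^2}\lesssim\mu^{|\tau|-\kappa}\sup|\varphi_o|\prod_{v\ne o}|\varphi_v|_{z_\Delta,\mu}
\]
uniformly in $\Delta,\mu,\eps,T$. Moreover $Z_{\eps,T}$ converges in $L^2$ as $\eps\to0$, and $\sup_\eps\|Z_{\eps,T}\|_{L^2}\to0$ as $T\to0$.
\end{lemma}

\begin{proof}
Compute $\E[Z_{\eps,T}Z_{\eps',T}]$ by Wick's theorem and split every resulting covariance as $\sC_{\le\mu}+\sC_{>\mu}$. Collect the pairs inside the counterterms and the pairs carrying $\sC_{\le\mu}$ into a diagram $\Gamma$ on two copies of $\tau$. For given $\Gamma$, the sum over $\cF$ is the one in \eqref{eq:A}. The expectation is thus a finite sum of integrals of $A^{\Gamma,+}_\mu$, in which the $k$ unpaired noise vertices are joined by kernels $\sC_{>\mu}$. These vertices are free, so the kernels simply contribute a factor $O(\mu^{k\beta})$.

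Write $V=V(z_\Delta,\mu)\asymp|\Delta|$ and normalise the test functions. We use Propositions~\ref{prop:bphz} and~\ref{prop:plus} together with \eqref{eq:omega}. If $\Gamma$ has two components, its integral is $O(V^2\mu^{2|\tau|-k\beta-2\kappa})$. If it is connected, its integral is $O(V\mu^{2|\tau|-k\beta+Q-2\kappa})$, and $\mu^Q\lesssim V$. (In the setting of Section~\ref{sec:spatial}, the degree is smaller by $2$ and the time of the second root contributes $\mu^2$.) This proves the bound.

The same estimate, with the root restricted to $0<t\le T$, gives the last claim. Weak convergence of the amplitudes and uniform convergence of $\sC_{>\mu}$ show, as in Step~4 above, that $\E[Z_{\eps,T}Z_{\eps',T}]$ has a limit as $\eps,\eps'\to0$. So $Z_{\eps,T}$ is Cauchy in $L^2$.
\end{proof}

\subsection{Pathwise bounds}

For $2^{-n-1}<\mu\le2^{-n}$ write $n=n_\mu$. Define the symmetric convex set of $\R^m$-valued functions
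\[
\cU_n=\Big\{\sum_{l=0}^n2^{-l\alpha}\sum_{\Lambda\text{ of level }l}\chi_\Lambda h_\Lambda\ :\ h_\Lambda\in\cH_\Lambda^m\Big\}\ .
\]
Fix $\bar u\in(\cC^\sigma)^m$. The supports of the $\chi_\Lambda$ of one level have bounded overlap and $\alpha\notin\{0,1\}$. By Lemma~\ref{lem:entropy}, all elements of $\cU_{n_\mu}$ and of $\bar u+\cU_{n_\mu}$ therefore satisfy \eqref{eq:size}.

Let $\Psi_n$ consist of the functions
\[
4^l\,G(y,\cdot)\one_\Lambda\ ,\qquad2^l\,X_iG(y,\cdot)\one_\Lambda\qquad(\Lambda\text{ of level }l\le n,\ y\in O_\Lambda)\ ,
\]
together with the functions $\int(\chi_*\psi)(y)G(y,\cdot)\,dy$. Here $\psi$ ranges over the unit ball of the ordinary space $C^{k}$ on a compact neighbourhood of the support of $\chi_*$, with $k=(n_0+1)\dim N$. For bounded $f=(f^1,\dots,f^m)$ supported in $S$ put
\[
\|f\|_n=\max_i\sup_{\psi\in\Psi_n}\Big|\int\psi f^i\Big|\ ,\qquad\|f\|_*=\sup_{n\ge0}2^{-n(2-\alpha)}\|f\|_n\ .
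\]
These seminorms increase with $n$ and are $\lesssim\sup|f|$. For $\mu\le1/2$ let $G_{>\mu}=\chi_*G-G_{\le\mu}$. By \eqref{eq:pieces},
\begin{equation}\label{eq:inU}
G_{>\mu}f\in\|f\|_*\,\cU_{n_\mu}\ ,\qquad\dot G_\mu f\in C\mu^{2-\alpha}\|f\|_{n_\mu}\,\cU_{n_\mu}\ .
\end{equation}

All the randomness that we need is measured by
\[
\fN_T(\eps)=\max_{\tau\in\cT,\ 0\leq j\le2}\ \sup_{\mu\le1/2}\ \mu^{-\beta-\delta n(\tau)+\delta/2}\sup_{\phi,\phi_i}\big\|\one_T\,D^jF^\tau_\mu[\phi](\phi_1,\dots,\phi_j)\big\|_{n_\mu}\ ,
\]
where $\phi\in\bar u+\cU_{n_\mu}$ and $\phi_i\in\cU_{n_\mu}$. Let $\fN_T(\eps,\eps')$ be the same seminorm of the difference of the functionals at $\eps$ and $\eps'$.

\begin{prop}\label{prop:path}
One has $\sup_\eps\E\,\fN_T(\eps)\to0$ as $T\to0$. For each $T$, $\E\,\fN_T(\eps)$ is bounded and $\E\,\fN_T(\eps,\eps')\to0$ as $\eps,\eps'\to0$.
\end{prop}

\begin{proof}
Fix $\tau$, $j$ and $n$. On the interval $\{n_\mu=n\}$, $F^\tau_\mu$ is a polynomial in $\log\mu$ of degree at most $n_0$. It is thus enough to consider $n_0+1$ equally spaced values of $\log\mu$.

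A function $\psi\in\Psi_n$ attached to a piece of level $l$ is $O(1/V_\psi)$, where $V_\psi$ is the volume of a ball of radius $2^{-l}$ centred at a fixed point of the piece. The cells of level $n$ which meet the piece have total volume $O(V_\psi)$. For the remaining $\psi$ the same holds on $S$ with $V_\psi=1$. It therefore suffices to bound, for each cell $\Delta$ of level $n$, the supremum of
\[
Z(\psi,\phi,\phi_1,\dots,\phi_j)=|\Delta|^{-1}\int_\Delta V_\psi\,\psi\,\one_T\,D^jF^\tau_\mu[\phi](\phi_1,\dots,\phi_j)\ .
\]
This depends only on the pieces $\Lambda$ for which $\Lambda$ or the support of $\chi_\Lambda$ meets $B(z_\Delta,C\mu)$. There are boundedly many of them at each level $l\le n$, and we discard the others.

Metrise the parameters by the supremum norm of $V_\psi\psi$ on $S$ and by the maximum over $\Lambda$ of the pseudometrics of Lemma~\ref{lem:entropy}. By Lemmas~\ref{lem:count} and~\ref{lem:moment}, $Z$ is a bounded Lipschitz map into $L^2$, with constant $O(\mu^{\beta+\delta n(\tau)-\kappa})$. For fixed $\eps$ it has continuous paths.

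The logarithm of the $\eta$-covering number of the parameter set is $O((1+n)\eta^{-1/(n_0+1)})$. For the $h_\Lambda$ this is Lemma~\ref{lem:entropy}. The functions $V_\psi\psi$ attached to a piece depend H\"older continuously on $y$ at scale $2^{-l}$, by \eqref{eq:interior}, so by doubling they contribute $O(1+|\log\eta|)$. The unit ball of $C^k$ contributes $O(\eta^{-\dim N/k})$.

All variables belong to the sum of the Wiener chaoses of order at most $n_0+1$. By hypercontractivity, any $\mathcal N$ such variables satisfy
\[
\Big\|\max_{i\le\mathcal N}|Z_i|\Big\|_{L^\varrho}\lesssim_\varrho(1+\log\mathcal N)^{(n_0+1)/2}\max_i\|Z_i\|_{L^2}\ .
\]
Let $\pi_i$ map the parameter set to a nearest point of a minimal $2^{-i}$-net. Apply this inequality to the increments $Z\circ\pi_{i'+1}-Z\circ\pi_{i'}$ and sum over $i'\ge i$. We obtain
\begin{equation}\label{eq:chain}
\big\|\sup|Z-Z\circ\pi_i|\big\|_{L^\varrho}\lesssim_\varrho(1+n)^C\,2^{-i/2}\,\mu^{\beta+\delta n(\tau)-\kappa}\ ,
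\end{equation}
and the same bound with $i=0$ for $\sup|Z|$.

Only $O(2^{nQ})$ cells meet $S$. Taking $\varrho$ large and $\kappa$ small, the contribution of level $n$ to $\fN_T(\eps)$ has expectation $O(2^{-n\delta/4})$, uniformly in $\eps$ and $T$. For the two limits it is thus enough to consider finitely many levels and cells. By \eqref{eq:chain} it is then enough to consider finitely many values of the parameters, and for these Lemma~\ref{lem:moment} applies.
\end{proof}

\section{Main results}\label{sec:main}

For $t>0$, the equation $Lu=F_0[u]$ reads
\begin{equation}\label{eq:ren}
\begin{aligned}
Lu={}&\sum_{\fl\in\fL}b_\fl\,f_\fl(u,\nabla u)\,\xi_{\fl,\eps}\,\be_\fl\\
&+\sum_{\tau}\frac1{\tau!}\Big(c^\tau_{\eps,0}\prod_v\Upsilon_v[u]+\sum_{v\ne o}c^\tau_{\eps,v}\cdot\nabla\big(\Upsilon_v[u]\big)\prod_{w\ne v}\Upsilon_w[u]\Big)\be_{\fl(o)}\ ,
\end{aligned}
\end{equation}
where $\tau\in\cT$ runs over the trees with $n(\tau)\ge1$ and $|\tau|\le0$. The right hand side is a smooth function of $(u,\nabla u)$, since $c^\tau_{\eps,v}\ne0$ only if $\Upsilon_v$ does not depend on $\nabla u$. The renormalisation functions are deterministic and do not depend on the initial condition. For $|\tau|>-2$ they are given by \eqref{eq:c} and do not depend on the initial time either. The terms with $|\tau|\le-2$ do not involve $u$.

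Let $u_0\in C^\infty_c(M;\R^m)$ and let $M_0\subset M$ be open and relatively compact. If $M$ is closed, take $M_0=M$. We enlarge $\chi_*$ so that it equals $1$ on $[0,1]\times M_0$ and put
\[
\bar u=\chi_*\big(u_0-G(\one_{0<t<1}Lu_0)\big)\ .
\]
This function belongs to $\cC^\sigma$, by \eqref{eq:Gdot} and $\sigma<2$. A \emph{mild solution} of \eqref{eq:ren} on $[0,T]$ with initial condition $u_0$ is a function $u$, bounded and continuous together with $\nabla u$, such that
\begin{equation}\label{eq:mild}
u=\bar u+\chi_*Gf\ ,\qquad f=\one_TF_0[u]\ .
\end{equation}

\begin{theorem}\label{thm:main}
Let Assumptions~\ref{ass:geo}, \ref{ass:ker} and~\ref{ass:sub} hold. Let the noise satisfy Assumption~\ref{ass:noise} or its variant in Section~\ref{sec:spatial}. Then there are a random time $T>0$ and a random distribution $u$ with the following properties.
\begin{enumerate}
\item With probability tending to one as $\eps\to0$, equation \eqref{eq:ren} has a unique mild solution $u_\eps$ on $[0,T]$ with initial condition $u_0$.
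\item One has $u_\eps\to u$ in probability in $\mathcal D'((0,T)\times M_0)$. If $\beta>-2$, the convergence is uniform on $[0,T]\times M_0$.
\item Two regularisations of the same noise whose union satisfies Assumption~\ref{ass:noise} give the same limit.
\end{enumerate}
In particular, this holds for all operators of Proposition~\ref{prop:examples}.
\end{theorem}

\begin{proof}
We first fix $T\in(0,1]$ and a realisation of the noise. Suppose that $\fN:=\fN_T(\eps)\le c_0$, where $c_0$ is a small deterministic constant independent of $\eps$ and $T$.

For $\lambda\in[0,1]$, replace every $f_\fl$ by $\lambda f_\fl$. This multiplies $F^\tau_\mu$ by $\lambda^{n(\tau)+1}$. It preserves \eqref{eq:Fflow} and does not increase $\fN$, so Steps~1 and~2 below hold uniformly in $\lambda$.

\emph{Step 1: an a priori bound.} We claim that a solution of \eqref{eq:mild} with $\|f\|_*\le1$ satisfies $\|f\|_*\le1/2$. For $\mu\le1/2$ put
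\[
u_\mu=\bar u+G_{>\mu}f\ ,\qquad R_\mu=f-\one_TF_\mu[u_\mu]\ .
\]
By \eqref{eq:inU}, $u_\mu\in\bar u+\cU_{n_\mu}$. Since $f$ is bounded, $u_\mu\to u$ and $\nabla u_\mu\to\nabla u$ uniformly as $\mu\to0$. For fixed $\eps$ the noise is bounded on $S$. The argument for \eqref{eq:crude} then shows that $R_\mu$ is bounded and tends to $0$ uniformly.

Now $\dot u_\mu=-\dot G_\mu f$, and all kernels are non-anticipative. So \eqref{eq:Fflow} yields
\begin{equation}\label{eq:R}
R_\mu=\int_0^\mu\one_T\Big(DF_\nu[u_\nu](\dot G_\nu R_\nu)+H_\nu[u_\nu]\Big)\dnu\ ,
\end{equation}
and inside $H_\nu$ we may replace $F^{\tau''}_\nu$ by $\one_TF^{\tau''}_\nu$. Recall that $\beta+2-\alpha=\delta$. By \eqref{eq:inU} and the definition of $\fN$,
\[
\big\|\one_TDF^\tau_\nu[u_\nu](\dot G_\nu g)\big\|_{n_\nu}\lesssim\fN\,\nu^{\delta n(\tau)+\delta/2}\,\|g\|_{n_\nu}\ .
\]
In particular $\|\one_TH_\nu[u_\nu]\|_{n_\nu}\lesssim\fN^2\nu^{\beta+\delta n_0}\le\fN^2\nu^\delta$.

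The quantity $\|R\|=\sup_\mu\|R_\mu\|_{n_\mu}$ is finite. Since $\|\cdot\|_{n_\mu}\le\|\cdot\|_{n_\nu}$ for $\nu\le\mu$, \eqref{eq:R} gives $\|R\|\lesssim\fN\|R\|+\fN^2$. For small $c_0$ we obtain $\|R\|\lesssim\fN^2$. Consequently
\begin{equation}\label{eq:expansion}
\big\|f-\one_TF_\mu[u_\mu]\big\|_{n_\mu}\lesssim\fN^2\ ,\qquad\|f\|_{n_\mu}\lesssim\fN\,\mu^{\beta-\delta/2}\ .
\end{equation}
As $\beta-\delta/2>\alpha-2$, it follows that $\|f\|_*\lesssim\fN$. This proves the claim for small $c_0$.

\emph{Step 2: a supremum bound for fixed $\eps$.} Let $\|f\|_*\le1$ and $W=\sup|f|$. If $W\geq 2^{2-\alpha}$, define $\mu\leq 1/2$ by $\mu^{\alpha-2}=W$. Write $u=u_\mu+G_{\le\mu}f$. By \eqref{eq:size} and \eqref{eq:Gdot},
\[
|u|\lesssim\mu^{-(-\alpha)_+}\ ,\qquad|\nabla u|\lesssim\mu^{-(1-\alpha)_+}\ .
\]
As in Lemma~\ref{lem:count}, this gives $|\Upsilon_v[u]|\lesssim\mu^{\theta_v}$, and $|\nabla(\Upsilon_v[u])|\lesssim\mu^{\theta_v-1}$ when $\Upsilon_v$ does not depend on $\nabla u$. For the counterterms we have $\sum_v\theta_v\ge\beta-|\tau|$ and $|\tau|\leq 0$, with $|\tau|\le-1$ whenever a gradient occurs. Every term in \eqref{eq:ren} is therefore $O(\mu^\beta)$, with a constant depending on $\eps$ and on the realisation. Thus $W\lesssim_\eps\mu^\beta=W^{1-\delta/(2-\alpha)}$, and so $W\lesssim_\eps1$.

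\emph{Step 3: existence.} By \eqref{eq:Gdot} and Assumption~\ref{ass:geo}, the integral of $|G|+|\nabla G|$ in the second variable over $S\cap(I\times M)$ is $O(|I|^{1/2})$. Hence \eqref{eq:mild} is a Volterra equation with a locally Lipschitz non-linearity. It has a unique solution as long as $(u,\nabla u)$ stays bounded. The set of $\lambda$ for which this solution reaches time $T$ is open, and on this set $f$ depends continuously on $\lambda$ in the supremum norm.

At $\lambda=0$ we have $f=0$. By continuity and Step~1, $\|f\|_*\le1/2$ on the connected component of $\lambda=0$. By Step~2, $f$ is uniformly bounded there, so this component is also closed. Hence a solution exists for $\lambda=1$, and it satisfies $\|f\|_*\le1/2$.

\emph{Step 4: comparison.} Let also $\fN_T(\eps')\le c_0$, and mark the corresponding objects with a prime. By \eqref{eq:inU}, $u_\nu-u'_\nu\in\|f-f'\|_*\,\cU_{n_\nu}$. The segment between $u_\nu$ and $u_\nu'$ lies in $\bar u+\cU_{n_\nu}$.

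Subtract the two equations \eqref{eq:R} and change one entry at a time: the functionals, the point at which they are evaluated, and the remainder. The change of the evaluation point is controlled by the bounds with $j=1,2$ in $\fN_T$. The estimates of Step~1 then give
\[
\|R-R'\|\lesssim c_0\big(\|R-R'\|+\|f-f'\|_*\big)+\fN_T(\eps,\eps')\ .
\]
In the same way, $f=\one_TF_\mu[u_\mu]+R_\mu$ gives
\[
\|f-f'\|_*\lesssim c_0\|f-f'\|_*+\|R-R'\|+\fN_T(\eps,\eps')\ .
\]
For small $c_0$ we conclude that $\|f-f'\|_*\lesssim\fN_T(\eps,\eps')$.

\emph{Step 5: conclusion.} By Proposition~\ref{prop:path} and the triangle inequality, $\fN_T(\eps)$ converges in $L^1$ to a limit $\fN_T(0)$, and $\E\,\fN_T(0)\to0$ as $T\to0$. Almost surely there is thus a largest $T\in\{2^{-j}:j\ge1\}$ with $\fN_T(0)<c_0$. For this $T$, the event $\fN_T(\eps)\le c_0$ has probability tending to one. Step~3 gives the first claim.

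By Step~4, the functions $f_\eps$ are Cauchy in probability for $\|\cdot\|_*$. By the definition of $\Psi_0$, the functions $u_\eps-\bar u=\chi_*Gf_\eps$ are then Cauchy in the dual of $C^k$. If $\beta>-2$, then $\alpha>0$, and \eqref{eq:inU} gives $\sup|\chi_*Gf|\lesssim\|f\|_*$. This proves the second claim. For the third, apply the argument with $\eps$ and $\eps'$ taken from the two different regularisations.
\end{proof}

\begin{remark}
The first bound in \eqref{eq:expansion} is uniform in $\eps$. It says that at every scale $\mu$ the right hand side of the equation equals its tree expansion $F_\mu[u_\mu]$, up to an error of order one. The limit thus has the local description that one expects from a modelled distribution.
\end{remark}

We finish with the equations of \cite{Sin23}.

\begin{corollary}
Let $L$ be as in Proposition~\ref{prop:examples} and let the $b_\fl$ be bounded and Borel, with compact support in space. Theorem~\ref{thm:main} applies to the following equations.
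\begin{enumerate}
\item For every $\beta>-2$, the generalised KPZ and g-PAM equations
\[
Lu=\sum_{i,j}b_{i,j}\,f_{i,j}(u)\,X_iu\,X_ju+b\,g(u)\,\xi\ ,
\]
as well as systems of such equations.
\item For every $\beta>-3$, the $\phi^4$ equation $Lu=-b\,u^3+\xi$, with the noise cut off in space if $M$ is not compact. Its counterterm has the form $c_\eps(z)u+c'_\eps(z)\cdot\nabla u$.
\end{enumerate}
\end{corollary}

\begin{proof}
In the first case $u$ is regular, and Assumption~\ref{ass:sub} reads $2(\beta+1)>\beta$ whenever $\nabla u$ is singular. In the second case it reads $3(\beta+2)>\beta$ whenever $u$ is singular.

For the $\phi^4$ equation, a tree with $n$ cubic vertices and $j$ noise vertices has $|\tau|=j(\beta+2)+2(n-1)$. Its product $\prod_v\Upsilon_v$ is a multiple of $u^{2n+1-j}$. A counterterm requires $j$ to be even. If $j\le2n-2$ and the tree has an edge, then $|\tau|>0$. So only $j=2n$ occurs, and the counterterm is linear in $u$.
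\end{proof}

\begin{remark}
For the Grushin fields $X_1=\partial_x$ and $X_2=\sin(2\pi x)\partial_y$ on $\mathbb T^2$ one has $Q=5$. The corollary then covers $\phi^4$ with space-time white noise ($\beta=-5/2$) and g-PAM with spatial white noise ($\beta=-3/2$). Power counting makes these equations two dimensional away from $\{\sin2\pi x=0\}$ and three dimensional on that set. On the circle the corollary covers the KPZ equation with space-time white noise, a H\"older continuous diffusivity and an arbitrary bounded measurable coupling.
\end{remark}

\end{document}
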